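\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{Im}

\title{\bf The minimax risk of matrix denoising\\ over Schatten balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Principal component analysis and related methods are routinely applied to matrices whose signal is only approximately of low rank. A standard way to express this is to bound the Schatten $q$-norm of the signal, that is, the $\ell_q$ norm of its singular values. Minimax rates over Schatten balls are known. However, to our knowledge, the leading constant has been found only for $q=2$, where the matrix structure plays no role.

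We determine the minimax risk over all estimators, up to a factor $1+o(1)$, for a matrix with proportionally growing dimensions observed in Gaussian noise. The result covers every $0<q\le\infty$ and every sequence of radii. For dense balls, the risk is obtained by minimizing a free Fisher information. For sparse balls it is explicit: over $n\times n$ matrices of nuclear norm at most $r$, with noise level $\sigma$ and $\sigma\sqrt n\ll r\ll\sigma n^{3/2}$, it is asymptotic to $\frac{4\sqrt6}{9}\sigma r\sqrt n$. We also find the second-order term of the limiting risk for large balls.
\end{abstract}

\noindent{\it Keywords:} Minimax Risk, Matrix Denoising, Schatten Norm, Singular Value Shrinkage, Free Fisher Information

\section{Introduction}

Recovering a matrix from a noisy copy of it is a basic task in multivariate analysis. We observe an $n\times p$ matrix $X=\Theta+Z$, where $\Theta$ is the signal and $Z$ is Gaussian noise. Let $\theta_1\ge\dots\ge\theta_p$ be the singular values of $\Theta$. When nothing is known about the singular vectors, prior knowledge is often expressed as a bound $\|\theta\|_q\le r$. These \emph{Schatten balls} describe several situations:
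\begin{enumerate}
\item For $q<1$, they model a signal of approximately low rank, with a few large singular values and a long tail of small ones.
\item For $q=1$, they are the nuclear norm balls that underlie convex methods for low-rank estimation.
\item For $q=\infty$, they bound the strength of every component. This is the matrix version of the bounded normal mean problem.
\end{enumerate}
In each case, the benchmark for an estimator is the minimax mean squared error over the ball. For a \emph{vector} in an $\ell_q$ ball, this benchmark was found, with its constant, by Pinsker~\cite{pinsker} for $q=2$ and by Donoho and Johnstone~\cite{dj} in general. Here we solve the corresponding problem for matrices.

Earlier work has approached it from three sides. First, rates for Schatten balls, with unspecified constants, appear in \cite{rt,nw}. Second, sharp constants are known for restricted families of estimators. Donoho and Gavish~\cite{dg} treat soft thresholding under a rank constraint. For signals of fixed rank, the best singular value shrinker is found in \cite{sn,gd17}, and thresholding rules over nuclear norm balls are compared in \cite{gd14}. Third, Bayes risks for rotation-invariant priors with a given limiting spectrum are studied in \cite{bun,maillard,pbm} for symmetric matrices, and in \cite{troiani,pm} for rectangular ones.

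We build most directly on Gavish and Donoho~\cite{gd17} and Troiani et al.~\cite{troiani}. The loss function $L$ in \eqref{eq:L} is taken from the former, and the expression $1-\Phi$ in \eqref{eq:M} was obtained by the latter as a Bayes risk. Neither result gives the minimax risk. A Schatten ball contains matrices of every rank and with unknown, widely varying spectra, and a minimax lower bound must apply to all estimators. Our contributions are the following.
\begin{enumerate}
\item For dense balls, $r\asymp p^{1/q}$, we identify the limiting minimax risk, and approach it with estimators that know neither $q$ nor $r$.
\item For sparse balls, $r=o(p^{1/q})$, we find the minimax risk up to a factor $1+o(1)$, with no further restriction on $r$.
\item We compute the limiting risk for small and for large radii. For square matrices, both constants have closed forms.
\end{enumerate}

The answer differs from the one for vectors. Over sparse $\ell_q$ balls with $q<2$, the vector risk carries a logarithmic factor, and thresholding attains it \cite{dj}. For matrices there is no logarithm. Moreover, for square matrices and $q=1$ the optimal constant is $1.089$, whereas the constants computed in \cite{gd14} for soft and hard thresholding are about $1.38$ and $1.73$.

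Section~\ref{sec:prelim} introduces the model and evaluates the loss of a shrinkage rule. Section~\ref{sec:main} contains the minimax theorems, and Section~\ref{sec:comp} computes the constants. Section~\ref{sec:disc} is a discussion. All proofs are in the Appendix.

\section{Preliminaries for denoising over Schatten balls}\label{sec:prelim}

\subsection{A model for matrix denoising}

We assume that
\begin{equation}\label{eq:model}
X=\Theta+Z\in\R^{n\times p},\qquad Z_{ij}\overset{\rm iid}{\sim}N(0,1/n),\qquad p\le n,\qquad p/n\to\gamma\in(0,1].
\end{equation}
For $0<q\le\infty$ and $r>0$, the minimax risk is
\[
R_n(q,r):=\inf_{\hat\Theta}\ \sup_{\|\theta\|_q\le r}\E\|\hat\Theta(X)-\Theta\|_F^2,
\]
where the infimum is over all measurable estimators. With noise variance $\sigma^2$ in place of $1/n$, the minimax risk is $n\sigma^2R_n\big(q,r/(\sigma\sqrt n)\big)$.

Write the singular value decomposition as $X=\sum_{k=1}^ps_ku_kv_k^\top$, where $s_1>\dots>s_p>0$ almost surely, and define
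\[
\delta_k:=u_k^\top\Theta v_k .
\]
This is the signal carried by the $k$th pair of \emph{sample} singular vectors. It is the ideal replacement for $s_k$, because for any numbers $b_k$,
\begin{equation}\label{eq:pyth}
\Big\|\sum_kb_ku_kv_k^\top-\Theta\Big\|_F^2=\|\Theta\|_F^2-\sum_k\delta_k^2+\sum_k(b_k-\delta_k)^2 .
\end{equation}

\subsection{An information functional for the spectrum}

Let $\mu_\Theta$ and $\rho_X$ be the empirical distributions of the singular values of $\Theta$ and $X$. We use the following theorem of Dozier and Silverstein~\cite[Theorem 1.1]{ds}, restated for singular values. If $\mu_\Theta$ converges weakly to a probability measure $\mu$ on $[0,\infty)$, then $\rho_X$ converges weakly, in probability, to a probability measure $\rho_\mu$. For $z$ in the upper half plane $\C^+$, the transform $m(z):=\int z(s^2-z^2)^{-1}d\rho_\mu(s)$ satisfies
\begin{equation}\label{eq:ds}
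m=\int\frac{d\mu(x)}{x^2/\omega_1-\omega_2},\qquad \omega_1:=z+\gamma m,\qquad\omega_2:=\omega_1-\frac{1-\gamma}{z}.
\end{equation}
For $\Theta=0$, the limit $\rho_0$ is the Marchenko--Pastur law of singular values. Its upper edge is $s_+:=1+\sqrt\gamma$.

For a probability measure $\rho$ on $[0,\infty)$ with density $f$, define
\begin{equation}\label{eq:Phi}
\Phi(\rho):=\frac{\pi^2\gamma^2}{3}\int_0^\infty f(s)^3\,ds+(1-\gamma)^2\int_0^\infty\frac{f(s)}{s^2}\,ds .
\end{equation}
The second term is omitted when $\gamma=1$, and $\Phi(\rho):=\infty$ if $\rho$ has no density. For $\gamma=1$, this is, up to normalization, the free Fisher information of Voiculescu~\cite{voic}. A rectangular version is studied in \cite{bg}.

\subsection{Deriving the loss of a shrinkage rule}

Let $\cG$ be the set of odd, smooth, compactly supported functions on $\R$. For an odd function $g$, put $g(X):=\sum_kg(s_k)u_kv_k^\top$. For $g\in\cG$, we consider the estimator $\hat\Theta_g:=X-g(X)$, and we define
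\[
D_\rho(g):=(1-\gamma)\int\frac{g(s)}{s}\,d\rho(s)+\gamma\iint\frac{sg(s)-tg(t)}{s^2-t^2}\,d\rho(s)\,d\rho(t)
\]
and $\Psi_\rho(g):=2D_\rho(g)-\int g^2d\rho$. All of the integrands extend to bounded continuous functions, so these quantities are weakly continuous in $\rho$.

\begin{proposition}[The limiting score]\label{prop:score}
For every $\mu$, the measure $\rho=\rho_\mu$ has a bounded density. There is a function $h\in L^2(\rho)$ such that $\int h^2d\rho=\Phi(\rho)$, and $D_\rho(g)=\int gh\,d\rho$ for all $g\in\cG$. Consequently,
\[
\Psi_\rho(g)=\Phi(\rho)-\|g-h\|_{L^2(\rho)}^2 .
\]
\end{proposition}

Given the sample singular vectors and the other singular values, $s_k$ has density proportional to
\begin{equation}\label{eq:cond}
e^{-ns^2/2+ns\delta_k}\,s^{n-p}\prod_{l\ne k}|s^2-s_l^2|,\qquad s_{k+1}<s<s_{k-1},
\end{equation}
where $s_0:=\infty$ and $s_{p+1}:=0$ \cite{choi,perry}. Integrating \eqref{eq:cond} by parts gives the unbiased risk estimate of \cite{cst}, and leads to the next result.

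\begin{proposition}[The loss of a shrinkage rule]\label{prop:loss}
Suppose that $\mu_\Theta\to\mu$, and let $\rho=\rho_\mu$ and $g\in\cG$. Then, in $L^1$,
\[
\frac1p\sum_kg(s_k)(s_k-\delta_k)\to\int gh\,d\rho,\qquad\frac1p\|\hat\Theta_g-\Theta\|_F^2\to1-\Psi_\rho(g).
\]
\end{proposition}

For lower bounds, we use the prior obtained by multiplying a fixed $\Theta$ on the left and right by independent Haar orthogonal matrices. Let $B(\Theta)$ be its Bayes risk. Schatten balls are invariant under these rotations, so $R_n(q,r)\ge B(\Theta)$ whenever $\|\theta\|_q\le r$.

\begin{proposition}[The Bayes rule preserves order]\label{prop:bayes}
The Bayes estimator has the form $\sum_kb_ku_kv_k^\top$, with data-dependent coefficients $b_1\ge\dots\ge b_p\ge0$. Its risk at $\Theta$ is $B(\Theta)$. Furthermore, $B(\Theta)\ge(1-C\theta_1^2)\|\Theta\|_F^2$ for $n\ge3$, where $C$ is an absolute constant.
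\end{proposition}

Order preservation is a classical theme in invariant estimation; see \cite{st}. We use it to show that the Bayes rule cannot exploit fluctuations of $\delta_k$ from one index to the next. As a result, we need neither a local law nor asymptotics of spherical integrals.

\section{Determining the minimax risk}\label{sec:main}

\subsection{Dense balls}

Let $\cP_q(\tau)$ be the set of probability measures on $[0,\infty)$ with $\int x^qd\mu\le\tau^q$, or with support in $[0,\tau]$ if $q=\infty$. Define
\begin{equation}\label{eq:M}
\cM_q(\tau):=1-\inf_{\mu\in\cP_q(\tau)}\Phi(\rho_\mu).
\end{equation}
Fix a sequence $g_1,g_2,\dots$ that is dense in $\cG$ for the uniform norm. Let $\hat\Theta^{(J)}$ be the estimator $\hat\Theta_{g_j}$ whose index $j\le J$ maximizes the observable quantity $\Psi_{\rho_X}(g_j)$.

\begin{theorem}[Minimax risk over dense balls]\label{thm:dense}
Let $0<q\le\infty$ and $r_n/p^{1/q}\to\tau\in(0,\infty)$. Then
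\[
R_n(q,r_n)/p\to\cM_q(\tau),
\]
and the infimum in \eqref{eq:M} is attained. Moreover,
\[
\lim_{J\to\infty}\limsup_{n\to\infty}\sup_{\|\theta\|_q\le r_n}\frac1p\,\E\|\hat\Theta^{(J)}-\Theta\|_F^2=\cM_q(\tau).
\]
\end{theorem}

\subsection{Sparse balls}

When $r_n=o(p^{1/q})$, the risk is $o(p)$, and a finer analysis is needed. For $t>\gamma^{1/4}$, let
\[
y(t):=\frac{\sqrt{(1+t^2)(\gamma+t^2)}}{t},\qquad d(t):=\frac{t^4-\gamma}{t^2y(t)},
\]
and let $y(t):=s_+$ and $d(t):=0$ for $0\le t\le\gamma^{1/4}$. For a rank-one signal of strength $t$, these are the limits of $s_1$ and $\delta_1$ \cite{bgn}. Define
\begin{equation}\label{eq:L}
L(t):=t^2-d(t)^2,\qquad\cS_n(q,r):=\max\Big\{\sum_{k=1}^pL(\theta_k):\theta\in[0,\infty)^p,\ \|\theta\|_q\le r\Big\}.
\end{equation}
The function $L$ is continuous, positive for $t>0$, and at most $t^2$, and it tends to $1+\gamma$ at infinity. We first extend the fixed-rank formulas to any rank $o(n)$; see \cite{huang} for related results on outliers.

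\begin{proposition}[Signals of sublinear rank]\label{prop:low}
Suppose that $\rank\Theta\le k_n$, where $1\le k_n=o(n)$, and that $\theta_1\le K$ for a constant $K$.
\begin{enumerate}
\item[(i)] Let $g\in\cG$ be such that $\eta(s):=s-g(s)$ vanishes on a neighborhood of $[-s_+,s_+]$. Then
\[
\E\|\hat\Theta_g-\Theta\|_F^2=\sum_k\Big[L(\theta_k)+\big\{\eta(y(\theta_k))-d(\theta_k)\big\}^2\Big]+o(k_n).
\]
\item[(ii)] It holds that $B(\Theta)\ge\sum_kL(\theta_k)-o(k_n)$.
\end{enumerate}
\end{proposition}

\begin{theorem}[Minimax risk over sparse balls]\label{thm:sparse}
Let $0<q\le\infty$, $r_n>0$ and $r_n/p^{1/q}\to0$. Then
\[
R_n(q,r_n)/\cS_n(q,r_n)\to1 .
\]
In particular, $R_n(q,r_n)\sim p^{1-2/q}r_n^2$ if $q\ge2$. If $q<2$ and $r_n\to\infty$, then
\[
R_n(q,r_n)\sim C_qr_n^q,\qquad C_q:=\max_{t>0}L(t)/t^q .
\]
\end{theorem}

\begin{remark}[The remaining radii]
If $r_n/p^{1/q}\to\infty$, then $R_n(q,r_n)\sim p$. Indeed, $X$ has risk $p$, the minimax risk increases with $r$, and $\cM_q(\tau)\to1$ by Theorem~\ref{thm:large} below. Every sequence of radii has a subsequence in one of these three regimes.
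\end{remark}

\section{Computation of $\cM_q(\tau)$}\label{sec:comp}

\subsection{Computation for small radii}

\begin{corollary}[Small radii]\label{cor:small}
As $\tau\to0$, we have $\cM_q(\tau)\sim\tau^2$ if $q\ge2$, and $\cM_q(\tau)\sim C_q\tau^q$ if $q<2$. When $\gamma=1$,
\[
C_q=\frac4{q+2}\Big(\frac{2q}{q+2}\Big)^{q/2},
\]
and the maximum defining $C_q$ is attained at $t^2=(q+2)/(2q)$.
\end{corollary}

Thus $C_1=4\sqrt6/9$ for square matrices. In a sparse nuclear norm ball, signals whose nonzero singular values all equal $\sqrt{3/2}$ are asymptotically least favorable. This lies strictly above the threshold $t=1$ at which a component first separates from the noise.

\subsection{Computation for large radii}

\begin{theorem}[Large radii]\label{thm:large}
Let $I_q:=\inf_{\mu\in\cP_q(1)}\Phi(\mu)$. As $\tau\to\infty$,
\[
\cM_q(\tau)=1-I_q\tau^{-2}+o(\tau^{-2}).
\]
When $\gamma=1$, we have $I_\infty=\pi^2/3$ and, for $q<\infty$,
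\[
I_q=\frac{\pi^2q}{(3q+2)A_q^2}\Big(\frac2{3q+2}\Big)^{2/q},\qquad A_q:=\int_0^1\sqrt{1-u^q}\,du .
\]
\end{theorem}

For square matrices this gives $I_1=9\pi^2/125$. It also gives $I_2=1$, in agreement with Pinsker's value $\tau^2/(1+\tau^2)$. The constant $I_\infty=\pi^2/3$ is the counterpart of the constant $\pi^2$ found by Bickel~\cite{bickel} for a bounded scalar mean.

\section{Discussion}\label{sec:disc}

We have determined the first-order minimax risk over every Schatten ball. Both lower bounds concern the quantities $\delta_k$, but they rest on different facts:
\begin{enumerate}
\item For dense balls, averages of $\delta_k$ over ranges of indices are asymptotically deterministic, and an order-preserving rule can use nothing more.
\item For signals of sublinear rank, the singular vectors in the noise bulk contribute negligibly to $\sum_k\delta_k^2$. Even an oracle that knows every $\delta_k$ gains nothing from them.
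\end{enumerate}

Several questions are left open. We have not solved the variational problem \eqref{eq:M} in closed form at intermediate radii. Our proofs give no rate of convergence, and they do not cover $p/n\to0$. It would also be useful to treat losses other than the Frobenius norm.

\appendix
\section{Theory and proofs}

\subsection{Standard facts}

We write $\|\cdot\|$ for the operator norm and $\langle A,B\rangle:=\tr(A^\top B)$. For each $\epsilon>0$, the probability that $\|Z\|>s_++\epsilon$ is exponentially small in $n$. If $F$ is $1$-Lipschitz in the Frobenius norm, and $O$ is uniform on either component of the orthogonal group of order $n\ge3$, then \cite[Chapter 5]{meckes}
\begin{equation}\label{eq:haar}
\log\E e^{t(F(O)-\E F(O))}\le Ct^2/n,\qquad t\in\R .
\end{equation}

Let $\cX:=\left(\begin{smallmatrix}0&X\\X^\top&0\end{smallmatrix}\right)$, and define $\cZ$ from $Z$ in the same way. For odd $g$, the upper right block of $g(\cX)$ is $g(X)$. For $g\in\cG$ and any $X,X'$,
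\begin{equation}\label{eq:pert}
\|g(X)-g(X')\|_F\le C_g\min\Big\{\|X-X'\|_F,\ \sqrt{\rank(X-X')}\Big\}.
\end{equation}
The first bound holds because a Lipschitz function of a symmetric matrix is Lipschitz in the Frobenius norm. For the second, the Helffer--Sj\"ostrand formula gives $g(\cX)=\int(\cX-z)^{-1}\chi(z)\,d^2z$, where $\chi$ has compact support and $|\chi(z)|\le C_g|\im z|$. The difference of the two resolvents has rank at most $2\rank(X-X')$ and operator norm at most $2/|\im z|$.

\subsection{Proofs of Section 2 results}

\begin{proof}[Proof of Proposition~\ref{prop:score}]
The function $m$ is the Stieltjes transform of the symmetrization of $\rho$. The denominator $Q(x):=x^2/\omega_1-\omega_2$ in \eqref{eq:ds} satisfies $-\im Q\ge\im\omega_2\ge\gamma\im m$. Hence
\[
\im m\ge\gamma\im m\int|Q|^{-2}d\mu\ge\gamma|m|^2\im m ,
\]
so $|m|\le\gamma^{-1/2}$, and $\rho$ has a bounded density $f$. If $\gamma<1$, then $\im\omega_2\ge(1-\gamma)/\epsilon$ at $z=i\epsilon$. This gives $|m(i\epsilon)|\le\epsilon/(1-\gamma)$, and therefore $\int s^{-2}d\rho\le1/(1-\gamma)$.

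Let $\tilde f(s):=f(|s|)/2$ and $H(s):=\mathrm{p.v.}\int\tilde f(t)(s-t)^{-1}dt$. Both functions lie in $L^2\cap L^3$. By antisymmetry of the Hilbert transform, every bounded, Lipschitz, odd $g$ satisfies
\begin{equation}\label{eq:hilb}
\iint\frac{sg(s)-tg(t)}{s^2-t^2}\,d\rho\,d\rho=\iint\frac{g(s)-g(t)}{s-t}\tilde f(s)\tilde f(t)\,ds\,dt=2\int gH\,d\rho .
\end{equation}
Thus $D_\rho(g)=\int gh\,d\rho$, with $h(s):=2\gamma H(s)+(1-\gamma)/s$.

The function $m$ belongs to the Hardy space $H^3(\C^+)$ and has boundary values $-H+i\pi\tilde f$. Its cube therefore integrates to zero over $\R$. Taking imaginary parts,
\[
\int H^2d\rho=\frac{\pi^2}3\int_\R\tilde f^3=\frac{\pi^2}{12}\int_0^\infty f^3 .
\]
If $\gamma<1$, apply \eqref{eq:hilb} to $g(s)=\mathrm{Re}\,(s-i\epsilon)^{-1}$, which tends to $1/s$ in $L^2(\rho)$. The middle expression equals $-\mathrm{Re}\,m(i\epsilon)^2$, which tends to zero. Hence $\int H(s)s^{-1}d\rho=0$. Expanding $h^2$ now gives \eqref{eq:Phi}.
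\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loss}]
The product of $g(s)$ and \eqref{eq:cond} vanishes at both ends of its interval, so its derivative integrates to zero. Note that $s_k-\delta_k=u_k^\top Zv_k$. Summing over $k$ gives
\[
n\,\E\langle Z,g(X)\rangle=\E\Big[\sum_kg'(s_k)+(n-p)\sum_k\frac{g(s_k)}{s_k}+\sum_{k\ne l}\frac{s_kg(s_k)-s_lg(s_l)}{s_k^2-s_l^2}\Big].
\]
Thus $p^{-1}\E\langle Z,g(X)\rangle=\E D_{\rho_X}(g)+o(1)\to D_\rho(g)$.

By \eqref{eq:pert}, the gradient of $Z\mapsto\langle Z,g(\Theta+Z)\rangle$ has norm at most $C_g(\sqrt p+\|Z\|_F)$. The Gaussian Poincar\'e inequality shows that the variance is $O(1)$, and the first claim follows. For the second, write
\[
\|\hat\Theta_g-\Theta\|_F^2=\|Z\|_F^2-2\langle Z,g(X)\rangle+\sum_kg(s_k)^2 ,
\]
and use that $\|Z\|_F^2/p\to1$ in $L^1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bayes}]
Let $\Theta'$ be drawn from the prior. Since $\|\Theta'\|_F$ is constant, the posterior mean is $\hat\Theta_B=n^{-1}\nabla\psi(X)$, where $\psi(x):=\log\E e^{n\langle x,\Theta'\rangle}$. The function $\psi$ is convex, and invariant under left and right orthogonal multiplication. Hence $\hat\Theta_B$ is equivariant, and its risk is constant on the support of the prior.

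A diagonal $x$ is fixed by flipping the signs of row $k$ and column $k$ together, and by flipping any row of index above $p$. So $\nabla\psi(x)$ is also diagonal, which gives the stated form. On diagonal matrices, $\psi$ is invariant under signed permutations. Monotonicity of the gradient, applied to a transposition and to a sign change, gives $(b_k-b_l)(s_k-s_l)\ge0$ and $b_ks_k\ge0$.

For the last claim, fix a matrix $A$. As a function of the left Haar factor, $\langle A,\Theta'\rangle$ is $\theta_1\|A\|_F$-Lipschitz, and has mean zero on each component. By \eqref{eq:haar} and the Donsker--Varadhan inequality,
\[
\langle A,\hat\Theta_B\rangle\le\mathrm{KL}+C\theta_1^2\|A\|_F^2/n ,
\]
where $\mathrm{KL}$ is the Kullback--Leibler divergence of the posterior from the prior. Optimizing over $A$ gives $\|\hat\Theta_B\|_F^2\le4C\theta_1^2\,\mathrm{KL}/n$. The mean of $\mathrm{KL}$ is the mutual information between $\Theta'$ and $X$, which is at most $n\|\Theta\|_F^2/2$. Finally, $B(\Theta)=\|\Theta\|_F^2-\E\|\hat\Theta_B\|_F^2$.
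\end{proof}

\subsection{Proofs of Section 3 results}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
\emph{Upper bound.} The set $\cP_q(\tau)$ is weakly compact. The map $\mu\mapsto\rho_\mu$ is weakly continuous. Indeed, if $\mu^i\to\mu$, we can choose matrices of increasing size such that $\mu_\Theta$ and $\E\rho_X$ are within $1/i$ of $\mu^i$ and $\rho_{\mu^i}$ in the L\'evy metric, and then apply \cite{ds} to this sequence.

It follows that $F_J(\mu):=1-\max_{j\le J}\Psi_{\rho_\mu}(g_j)$ is continuous. Since $\rho_\mu$ has no atom at zero, the $g_j$ are dense in $L^2(\rho_\mu)$. By Proposition~\ref{prop:score}, $F_J(\mu)$ decreases to $1-\Phi(\rho_\mu)$. By compactness, this limit attains its maximum on $\cP_q(\tau)$, and $\max F_J\downarrow\cM_q(\tau)$.

Take any sequence of matrices with $\|\theta\|_q\le r_n$. Each subsequence has a further subsequence along which $\mu_\Theta\to\mu$ for some $\mu\in\cP_q(\tau)$. Along it, Proposition~\ref{prop:loss} shows that, for each $j\le J$,
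\[
p^{-1}\|\hat\Theta_{g_j}-\Theta\|_F^2-\{1-\Psi_{\rho_X}(g_j)\}\to0\quad\text{in }L^1 .
\]
So the risk of $\hat\Theta^{(J)}$, divided by $p$, tends to $F_J(\mu)\le\max F_J$. Letting $J\to\infty$ gives the upper bounds in both assertions.

\emph{Lower bound.} Fix $\mu\in\cP_q(\tau)$, and let $\rho=\rho_\mu$. Let the singular values of $\Theta$ be zero and the quantiles of $\mu$ at $1/p,\dots,(p-1)/p$, all multiplied by $r_n/(\tau p^{1/q})$. Then $\|\theta\|_q\le r_n$ and $\mu_\Theta\to\mu$. It suffices to prove that $\liminf B(\Theta)/p\ge1-\Phi(\rho)$.

Fix $T>0$ and $g\in\cG$. Put
\[
\eta(s):=s-g(s),\qquad e_k:=\eta(s_k)-\delta_k,\qquad\epsilon:=\|g-h\|_{L^2(\rho)}.
\]
We work on the event $\|Z\|\le3$, on which $|s_k-\delta_k|\le3$ for all $k$. We claim that
\begin{equation}\label{eq:partial}
E_n(t):=\frac1p\sum_{k:\,s_k\le t}e_k\ \to\ \int_0^t(h-g)\,d\rho\quad\text{uniformly on }[0,T],\text{ in probability}.
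\end{equation}
For fixed $t$ and small $a>0$, approximate the indicator of $[0,t]$ on $[0,\infty)$ by a function in $\cG$ that takes values in $[0,1]$ there, and differs from the indicator only on $[0,a]\cup[t,t+a]$. Apply Proposition~\ref{prop:loss} to this function. The approximation error vanishes as $a\to0$, because the $e_k$ are bounded and $\rho$ has a bounded density. For the same reason, convergence on a fine finite grid gives uniformity. This proves \eqref{eq:partial}. In particular, $\sup_{[0,T]}|E_n|\le\epsilon+o_P(1)$.

Let $b_k$ be the Bayes coefficients, and let $b_k':=\min(b_k,T+3)$. If $s_k\le T$, then $\delta_k\le T+3$, so
\[
(b_k-\delta_k)^2\ge(b_k'-\delta_k)^2\ge e_k^2+2\{b_k'-\eta(s_k)\}e_k .
\]
By \eqref{eq:pyth},
\begin{equation}\label{eq:compare}
\|\hat\Theta_B-\Theta\|_F^2\ge\|\hat\Theta_g-\Theta\|_F^2-\sum_{s_k>T}e_k^2+2\sum_{s_k\le T}b_k'e_k-2\sum_{s_k\le T}\eta(s_k)e_k .
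\end{equation}
We bound the three sums, each divided by $p$.
\begin{enumerate}
\item The first is at most $\int_T^\infty(18+2g^2)\,d\rho+o_P(1)$.
\item For the second, write $b_k'=\int_0^{T+3}\mathbf 1\{b_k'>u\}\,du$. By order preservation, for each $u$ the sum of $e_k/p$ over $\{k:s_k\le T,\ b_k'>u\}$ has the form $E_n(T)-E_n(t)$. So the second sum is at most $2(T+3)\epsilon+o_P(1)$ in absolute value.
\item By \eqref{eq:partial} and integration by parts, the third tends to $\int_0^T\eta\,(h-g)\,d\rho$. This is at most $(T+\|g\|_{L^2(\rho)})\epsilon$ in absolute value.
\end{enumerate}
The first term on the right of \eqref{eq:compare}, divided by $p$, tends to $1-\Phi(\rho)+\epsilon^2$. The left side is nonnegative, so these bounds in probability pass to its expectation. Letting $g\to h$ in $L^2(\rho)$, we obtain
\[
\liminf B(\Theta)/p\ge1-\Phi(\rho)-\int_T^\infty(18+2h^2)\,d\rho .
\]
Now let $T\to\infty$.
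\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:low}]
We adapt the fixed-rank argument of \cite{bgn}. Write $\Theta=U\Delta V^\top$, with $\Delta=\diag(\theta_1,\dots,\theta_{k_n})$. Put $W:=\diag(U,V)$ and $\Lambda:=\left(\begin{smallmatrix}0&\Delta\\\Delta&0\end{smallmatrix}\right)$, so that $\cX=\cZ+W\Lambda W^\top$.

\emph{Step 1: the noise resolvent.} For $z\notin[-s_+,s_+]$, let $w=w(z)$ be the root of $z^2=(1+w)(\gamma+w)/w$ with $|w|>\sqrt\gamma$. By the Marchenko--Pastur law, the normalized traces of the two diagonal blocks of $(z-\cZ)^{-1}$ tend to $a_1:=z/(w+1)$ and $a_2:=z/(w+\gamma)$. We claim that
\begin{equation}\label{eq:iso}
M(z):=W^\top(z-\cZ)^{-1}W\quad\text{satisfies}\quad\|M(z)-\diag(a_1I,a_2I)\|=o_P(1).
\end{equation}
The law of $M(z)$ is unchanged if $U$ and $V$ are multiplied by independent uniform rotations. Condition on $Z$, on the likely event that the resolvent is bounded. For fixed unit vectors, the bilinear form of $M(z)$ is a Lipschitz function of the rotations, and its mean is determined by the two block traces. By \eqref{eq:haar}, a deviation of size $\epsilon$ has probability at most $Ce^{-cn\epsilon^2}$. A union bound over a net with $e^{O(k_n)}$ points proves \eqref{eq:iso}.

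\emph{Step 2: the spectral measures.} For $z\in\C^+$, we have $W^\top(z-\cX)^{-1}W=(M^{-1}-\Lambda)^{-1}$. This has norm at most $1/\im z$. So does the same expression with $M$ replaced by its limit, because $\im(1/a_i)\ge\im z$. By \eqref{eq:iso}, the two differ by $o_P(1)$ in norm. After reordering coordinates, the limiting expression is the direct sum, over $t=\theta_1,\dots,\theta_{k_n}$, of
\begin{equation}\label{eq:N}
\frac1{w-t^2}\begin{pmatrix}(w+\gamma)/z&t\\t&(w+1)/z\end{pmatrix}=\int\frac{N_t(dx)}{z-x}.
\end{equation}
Here $N_t$ is the limiting spectral measure in the case $k_n=1$. It is a positive semidefinite $2\times2$ matrix measure of total mass $I$. It is supported in $[-s_+-t,s_++t]$, and is weakly continuous in $t$. Linear combinations of the functions $x\mapsto(z-x)^{-1}$ and their conjugates are dense in $C_0(\R)$, and $\|\cX\|\le K+3$ with probability tending to one. So, for every continuous $\phi$,
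\begin{equation}\label{eq:func}
\Big\|W^\top\phi(\cX)W-\bigoplus_k\int\phi\,dN_{\theta_k}\Big\|=o_P(1).
\end{equation}

Outside $[-s_+,s_+]$, the only singularities of \eqref{eq:N} are poles at $\pm y(t)$, present when $t>\gamma^{1/4}$. Since $dz/dw=(1-\gamma/w^2)/(2z)$, the residues are
\begin{equation}\label{eq:atoms}
N_t(\{\pm y\})=\frac{1-\gamma/t^4}{2y}\begin{pmatrix}(t^2+\gamma)/y&\pm t\\\pm t&(t^2+1)/y\end{pmatrix},\qquad y=y(t).
\end{equation}
The entry $N_t^{22}$ has no atom in $[-s_+,s_+]$. To see this, note that the boundary values of $w$ there are negative or lie on the circle $|w|=\sqrt\gamma$. So the denominator $z(w-t^2)$ can vanish in only two ways. At $z=0$, the numerator $w+1$ also vanishes. At $z=\pm s_+$ with $t=\gamma^{1/4}$, the singularity is only an inverse square root.

\emph{Step 3: proof of (i).} For fixed real $z>s_+$, the matrix $z-\cZ$ is positive definite with probability tending to one. By Sylvester's law of inertia, $\#\{k:s_k>z\}$ is then the number of eigenvalues of $M^{1/2}\Lambda M^{1/2}$ that exceed one. By \eqref{eq:iso}, these eigenvalues are $\pm\theta_k/\sqrt{w(z)}+o_P(1)$, uniformly in $k$. Also, $t>\sqrt{w(z)}$ if and only if $y(t)>z$. Applying this on a fine finite grid of values of $z$ gives
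\[
\max_{k\le k_n}|\max(s_k,s_+)-y(\theta_k)|=o_P(1).
\]
Since $s_k\le\|Z\|$ for $k>k_n$, it follows that $\|\eta(X)\|_F^2=\sum_k\eta(y(\theta_k))^2+o_P(k_n)$. By \eqref{eq:func} and \eqref{eq:atoms},
\[
\langle\Theta,\eta(X)\rangle=\tr\{\Delta U^\top\eta(X)V\}=\sum_k\eta(y(\theta_k))\,d(\theta_k)+o_P(k_n).
\]
As $\hat\Theta_g=\eta(X)$, this proves (i) in probability.

To pass to expectations, choose $\epsilon>0$ such that $\eta=0$ on $[0,s_++\epsilon]$. If $\|Z\|\le s_++\epsilon$, the loss is at most a constant times $k_n$. The complementary event has exponentially small probability, and the loss is always at most $2\|Z\|_F^2+C_gp$.

\emph{Step 4: proof of (ii).} By \eqref{eq:pyth} and Proposition~\ref{prop:bayes}, $B(\Theta)\ge\|\Theta\|_F^2-\E\sum_k\delta_k^2$. Fix $\epsilon>0$. Choose finitely many continuous, even functions $\phi_i\ge0$ such that $\sum_i\phi_i^2=1$ on $[-K-3,K+3]$, and such that on $[0,\infty)$ each is supported in an interval of length $\epsilon$. Let $P_i$ and $Q_i$ be the diagonal blocks of $W^\top\phi_i(\cX)W$. On the event $\|Z\|\le3$,
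\[
\sum_k\delta_k^2\le\sum_i\sum_{k,l}\phi_i(s_k)\phi_i(s_l)(u_k^\top\Theta v_l)^2\le\sum_i\tr(\Delta P_i\Delta Q_i).
\]
On $[-K-3,K+3]^2$, the Cauchy--Schwarz inequality and the support condition give
\[
\sum_i\phi_i(x)\phi_i(x')\le\kappa_\epsilon(x,x'):=\min\Big\{1,\ \big(2-\big||x|-|x'|\big|/\epsilon\big)_+\Big\}.
\]
By \eqref{eq:func},
\[
\sum_k\delta_k^2\le\sum_{k\le k_n}G_\epsilon(\theta_k)+o_P(k_n),\qquad G_\epsilon(t):=t^2\iint\kappa_\epsilon\,dN_t^{11}\,dN_t^{22}.
\]
The same bound holds in expectation, because $\sum_k\delta_k^2\le\|\Theta\|_F^2\le K^2k_n$.

As $\epsilon\downarrow0$, the continuous functions $G_\epsilon(t)$ decrease to $t^2(N_t^{11}\otimes N_t^{22})\{|x|=|x'|\}$. Only the atoms \eqref{eq:atoms} contribute to this limit, which therefore equals $d(t)^2$. By Dini's theorem, the convergence is uniform on $[0,K]$. Thus $\E\sum_k\delta_k^2\le\sum_kd(\theta_k)^2+o(k_n)$, as required.
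\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Write $r=r_n$ and $\cS=\cS_n(q,r)$. By passing to subsequences, it suffices to treat two cases.

\emph{Case 1: $q\ge2$, or $q<2$ and $r\to0$.} The maximum of $\|\Theta\|_F^2$ over the ball is attained at $\theta=rp^{-1/q}(1,\dots,1)$ if $q\ge2$, and at $\theta=(r,0,\dots,0)$ if $q<2$. In both cases $\theta_1\to0$, so this maximum eventually equals $\cS$. The zero estimator gives $R_n\le\cS$, and Proposition~\ref{prop:bayes} gives $R_n\ge(1-o(1))\cS$.

\emph{Case 2: $q<2$ and $\liminf r>0$.} Since $L(t)\le C_qt^q$, we have $\cS\le C_qr^q$. Taking $\lfloor(r/t)^q\rfloor=o(p)$ coordinates equal to a small fixed $t$ shows that $\cS\asymp r^q$. If $r\to\infty$, taking $t$ to maximize $L(t)/t^q$ shows that $\cS\sim C_qr^q$. It therefore suffices to prove that $R_n=\cS+o(r^q)$.

Fix $K>1$. For $\Theta$ in the ball, write $\Theta=\Theta^-+\Theta^\circ+\Theta^+$, where the three terms contain the singular values in $[0,1/K]$, $(1/K,K]$ and $(K,\infty)$. Then
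\begin{equation}\label{eq:split}
\|\Theta^-\|_F^2\le K^{q-2}r^q,\qquad\rank\Theta^\circ\le K^qr^q=o(n),\qquad\rank\Theta^+\le K^{-q}r^q .
\end{equation}

For the lower bound, let $\Theta$ attain $\cS$. The matrix $\Theta^\circ$ lies in the ball. By Proposition~\ref{prop:low}(ii) and \eqref{eq:split},
\[
R_n\ge B(\Theta^\circ)\ge\cS-\big(K^{q-2}+K^{-q}\sup L\big)r^q-o(r^q).
\]
Now let $K\to\infty$.

For the upper bound, we approximate the shrinker of \cite{sn,gd17}. It is given by $\eta^*(s):=s^{-1}\{(s^2-1-\gamma)^2-4\gamma\}^{1/2}$ for $s\ge s_+$, and by $\eta^*(s):=0$ for $0\le s<s_+$. It is continuous, $\eta^*(y(t))=d(t)$, and $s-\eta^*(s)\to0$ at infinity. So $\eta^*$ is a uniform limit of functions $\eta$ of the type in Proposition~\ref{prop:low}(i). Both $\eta(y(t))$ and $d(t)$ vanish for $t\le\gamma^{1/4}$. Given $\epsilon>0$, we can therefore choose $g\in\cG$ such that $\{\eta(y(t))-d(t)\}^2\le\epsilon t^q$ for all $t\ge0$.

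Take any sequence $\Theta$ in the balls. The estimation error is $\hat\Theta_g-\Theta=Z-g(\Theta+Z)$. By \eqref{eq:pert} and \eqref{eq:split},
\[
\|g(\Theta+Z)-g(\Theta^\circ+Z)\|_F\le C_g\big(K^{q/2-1}+K^{-q/2}\big)r^{q/2}.
\]
Applying Proposition~\ref{prop:low}(i) to $\Theta^\circ$ gives
\[
\big(\E\|\hat\Theta_g-\Theta\|_F^2\big)^{1/2}\le\big(\cS+\epsilon r^q+o(r^q)\big)^{1/2}+C_g\big(K^{q/2-1}+K^{-q/2}\big)r^{q/2}.
\]
Let $n\to\infty$, then $K\to\infty$, and finally $\epsilon\to0$.
\end{proof}

\subsection{Proofs of Section 4 results}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
Let $\tau_i\to0$. By Theorem~\ref{thm:dense}, we can choose increasing $n_i$ such that $r_i:=\tau_ip^{1/q}$ satisfies $|R_{n_i}(q,r_i)/p-\cM_q(\tau_i)|\le\tau_i^2/i$. If $q<2$, we can also arrange that $r_i\ge i$. Theorem~\ref{thm:sparse} applies along this sequence and gives the first claim.

When $\gamma=1$ and $t>1$, we have $d(t)=t-1/t$, and so $L(t)=2-t^{-2}$. The ratio $L(t)/t^q$ increases on $(0,1]$. On $(1,\infty)$, its only critical point is $t^2=(q+2)/(2q)$. Substitution gives $C_q$.
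\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Dilating a measure by a factor $a$ multiplies $\Phi$ by $a^{-2}$. By Weyl's inequality, $|s_k-\theta_k|\le\|Z\|$, so the quantiles of $\rho_\mu$ and $\mu$ differ by at most $2$. Hence $\rho_\mu\in\cP_q(\tau+o(\tau))$, uniformly over $\mu\in\cP_q(\tau)$. This gives $\liminf\tau^2\{1-\cM_q(\tau)\}\ge I_q$.

For the reverse inequality, we may restrict the infimum defining $I_q$ to measures with a smooth density supported in a compact subset of $(0,\infty)$. This follows by truncating, renormalizing and mollifying the density, and then dilating slightly to restore the constraint.

Fix such a $\mu$, and let $\mu^\tau\in\cP_q(\tau)$ be its dilation by $\tau$. Let $\rho^\tau$ be the dilation of $\rho_{\mu^\tau}$ by $1/\tau$. For large $\tau$, the measures $\rho^\tau$ are supported in a fixed compact interval $J\subset(0,\infty)$. By \eqref{eq:ds}, the transform $m_\tau$ of $\rho^\tau$ satisfies
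\[
m_\tau=\omega_1S(\omega_1\omega_2),\qquad\omega_1=z+\frac{\gamma m_\tau}{\tau^2},\qquad\omega_2=\omega_1-\frac{1-\gamma}{\tau^2z},
\]
where $S(\zeta):=\int(x^2-\zeta)^{-1}d\mu(x)$. The proof of Proposition~\ref{prop:score} gives $|m_\tau|\le\tau\gamma^{-1/2}$. Thus $\omega_1$ and $\omega_2$ equal $z+O(1/\tau)$, uniformly over $\mathrm{Re}\,z\in J$ and $0<\im z\le1$.

Both lie in the open first quadrant, so $\omega_1\omega_2\in\C^+$. The function $S$ is bounded and uniformly continuous there. Hence $m_\tau(z)\to zS(z^2)$ uniformly, and the density of $\rho^\tau$ converges uniformly to that of $\mu$. Therefore $\tau^2\Phi(\rho_{\mu^\tau})=\Phi(\rho^\tau)\to\Phi(\mu)$, which proves the expansion.

Now let $\gamma=1$. For $q=\infty$, Jensen's inequality shows that the uniform density on $[0,1]$ minimizes $\int f^3$, so $I_\infty=\pi^2/3$. For $q<\infty$, let $a^q:=(3q+2)/2$ and
\[
f_*(s):=(aA_q)^{-1}\big\{1-(s/a)^q\big\}_+^{1/2}.
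\]
Since $\int_0^1u^q\sqrt{1-u^q}\,du=2A_q/(3q+2)$, this is a probability density with $q$th moment equal to one. Any density $f$ with $q$th moment at most one satisfies
\[
\int f_*^2f\ge(aA_q)^{-2}(1-a^{-q})=\int f_*^3 .
\]
Integrating $f^3\ge f_*^3+3f_*^2(f-f_*)$ shows that $f_*$ is optimal. So $I_q=\frac{\pi^2}3(aA_q)^{-2}(1-a^{-q})$, which is the stated value.
\end{proof}

\end{document}
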